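\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\p}{\partial}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cD}{\mathcal{D}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cV}{\mathcal{V}}
\newcommand*{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\arsinh}{arsinh}

\title[A non-2D frequency below $3/2$]{A non-2D frequency below $3/2$ in the Signorini problem of three-dimensional elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

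\begin{document}
\begin{abstract}
We construct a homogeneous, linearly elastic material in $\R^3$, with positive definite elasticity tensor, and a solution of the frictionless Signorini problem with flat obstacle which is not $C^{1,2/5}$.

Hence the $C^{1,1/2}$ regularity of isotropic bodies fails for anisotropic bodies in the physical dimension. It fails for an open set of tensors.

The normal displacement vanishes to order about $1.39$ at a point where infinitely many contact regions accumulate.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The Signorini problem}
A homogeneous linearly elastic material is described by a positive definite quadratic form $W$ on symmetric $3\times3$ matrices. Let the body occupy the half ball $B_1^+\subset\R^3$ and rest without friction on the rigid plane $\{x_3=0\}$. Write $B_r'=B_r\cap\{x_3=0\}$.

A displacement $u\in H^1(B_1^+;\R^3)$ solves the Signorini problem if $u_3\ge0$ on $B_1'$ and
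\begin{equation}\label{eq:S}
\int_{B_1^+}W(\sym\nabla u)\le\int_{B_1^+}W(\sym\nabla v)
\end{equation}
for every $v$ that equals $u$ near $\p B_1$ and has $v_3\ge0$ on $B_1'$.

The order of vanishing of $u_3$ at a free boundary point is called the frequency. The contact pressure is obtained from $u_3$ through a positive, even, $1$-homogeneous Fourier multiplier. On functions of one variable, any such multiplier is a multiple of the half-Laplacian. So 2D solutions do not detect the anisotropy, and their lowest frequency is $3/2$ for every $W$. The regularity question is whether $3/2$ is also the lowest frequency in 3D, that is, whether all solutions are $C^{1,1/2}$.

\subsection{Main result}
\begin{theorem}\label{thm:main}
There is a nonempty open set of positive definite forms $W$ for which the Signorini problem \eqref{eq:S} in $B_1^+\subset\R^3$ has a solution with
\begin{equation}\label{eq:order}
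c\,r^{1.394}\le\fint_{B_r'}u_3\le C\,r^{1.39}\qquad\text{for all}\quad r\in(0,1),
\end{equation}
for some $c,C>0$. In particular, $u$ is not $C^{1,2/5}$ in any neighborhood of the origin.
\end{theorem}

The last assertion follows from \eqref{eq:order}. Indeed, if the trace of $u_3$ were $C^{1,2/5}$, it would attain its minimum $0$ at the origin, and so it would be $O(|x|^{1.4})$.

\begin{remark}
The material is a soft matrix reinforced by four families of parallel fibers, see \eqref{eq:W}. Adding dummy variables gives examples in every dimension $n\ge3$.
\end{remark}

\subsection{Comments}
Existence of solutions is due to Fichera \cite{F}. Kinderlehrer \cite{K} proved that solutions are $H^2$, hence $C^{0,1/2}$ in 3D, and that they are $C^{1,\alpha}$ in 2D.

For isotropic materials, Schumann \cite{Sc} obtained $C^{1,\alpha}$ regularity in all dimensions, and Andersson \cite{A} proved the optimal $C^{1,1/2}$ estimate. R\"uland--Shi \cite{RS} reduced the isotropic problem to the obstacle problem for the half-Laplacian, where the same estimate is due to Athanasopoulos--Caffarelli \cite{AC}.

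For anisotropic materials this reduction gives an operator which in general has no maximum principle. The same difficulty limits the known regularity for anisotropic interaction energies, see \cite{BX}. To our knowledge, it was open whether the $C^{1,1/2}$ estimate holds for all three-dimensional elastic materials. Theorem~\ref{thm:main} shows that it does not.

In 3D elasticity the boundary operator depends on only $21$ constants, so it cannot be chosen to fit a prescribed singular function. This is the main constraint on the construction.

The exponent $1.39$ is not optimized, and we do not determine the best regularity valid for all $W$.

\subsection{Connection with the thin obstacle problem}
Franceschini--Savin \cite{FS} discovered that the scalar thin obstacle problem in $\R^3$ has frequencies which do not occur in $\R^2$. Their idea is to prescribe the contact set within a family, and to build a candidate which satisfies the sign conditions for every value of the parameter. The candidate solves the problem up to a scalar defect, which is removed by the intermediate value theorem. A blow-up in a large parameter then locates the frequency.

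Our construction resembles this scheme, and produces a non-2D frequency \emph{below} $3/2$. In \cite{FS} the candidate is the angular primitive of a positive eigenfunction, which requires rotation invariance. Here the signs come from the angular integral of a nonnegative function, see \eqref{eq:sign}, and there are eleven defects at each scale.

Informally, the mechanism is the following. For our material, the deflection caused by a small contact region travels along six special directions. In each of them it forms a ridge with parabolic profile and sharp edges. We arrange that three ridges cross over a shallow well and split it into four much sharper wells. Three of these touch the obstacle and send new ridges across the fourth, where the picture repeats. Each repetition divides lengths by $R^{1.25}$ and multiplies second derivatives by $R^{0.76}$, for a large $R$. The frequency is thus $2-0.76/1.25=1.392$.

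Several ingredients are classical. For the propagation of disturbances in materials with stiff fibers, see \cite{Sp}. The anisotropic Hertz solution is due to Willis \cite{W1}. We find its ellipse by a minimization, as is done for interaction energies in \cite{CS,MMRSV}. The correspondence between polynomial indenters and weighted polynomial pressures on an ellipse goes back to Galin \cite{G} and Willis \cite{W2}.

\subsection{Structure of the paper}
Section~\ref{sec:proof} contains the construction, and deduces Theorem~\ref{thm:main} from three propositions.

Section~\ref{sec:asymptotics} proves the asymptotics of one step as $R\to+\infty$. Section~\ref{sec:profile} treats the piecewise quadratic limit profile. Section~\ref{sec:green} proves the estimates on the Green function of the material.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Notation and the limit profile}
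From now on $x=(x_1,x_2)$ is a point of the boundary plane, and $B_r$ is a disc. Fix
\[
t=\tfrac6{25},\qquad a=1-t=0.76,\qquad Jx=\frac{(x_1-tx_2,\ tx_1-x_2)}{\sqrt{1-t^2}},
\]
so that $J^2=\mathrm{Id}$. We use the six pairwise independent linear forms
\[
p_1=x_1,\quad p_2=x_2,\quad p_3=x_1+x_2,\qquad p_{j+3}=p_j\circ J .
\]

A \emph{profile} is a function
\[
P=q+\sum_{j=1}^3b_j(\pi_j)_+,\qquad \pi_j=(p_j-\alpha_j)(\beta_j-p_j),
\]
where $\alpha_1=\alpha_2=0$, $\beta_1=1$ and
\[
q=(1+h)(x_1-tx_2)^2+(1-h)(tx_1-x_2)^2+\ell_0+\ell_1x_1+\ell_2x_2 .
\]
We call $\{\pi_j>0\}$ the $j$-th strip. We add a number $\gamma$, which will measure the separation of scales, and collect the parameters in
\[
z=(h,\ell_0,\ell_1,\ell_2,b_1,b_2,b_3,\beta_2,\alpha_3,\beta_3,\gamma)\in\R^{11}.
\]

The \emph{sites} of the profile are
\[
X_0=(1,\beta_2),\qquad X_1=(\alpha_3,0),\qquad X_2=(0,\alpha_3),\qquad X_3=(0,0).
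\]
The site $X_i$ lies on an edge of the $j$-th strip for $j\in I_i$, where
\[
I_0=I_3=\{1,2\},\qquad I_1=\{2,3\},\qquad I_2=\{1,3\}.
\]
For $j\in I_i$ define the numbers $\phi_{ij}$ and $e_{ij}$ by
\begin{equation}\label{eq:phi}
\nabla\Big(q+\sum_{j\notin I_i}b_j(\pi_j)_++\sum_{j\in I_i}\phi_{ij}b_j\pi_j\Big)(X_i)=0,\qquad e_{ij}=1-|2\phi_{ij}-1| .
\end{equation}
Given a constant $\omega$, the \emph{limit defect} $F(z)\in\R^{11}$ has the components
\begin{equation}\label{eq:F}
\begin{gathered}
P(X_i)\quad(0\le i\le3),\qquad p_4(X_1-X_0),\qquad p_6(X_3-X_0),\\
\gamma(e_{31}-e_{32}),\qquad\gamma(e_{01}-e_{02}),\qquad\gamma(e_{01}-e_{31}),\\
\gamma\big(e_{01}-\tfrac32e_{21}+\tfrac12e_{23}\big),\qquad \omega+\gamma\big(e_{01}-\tfrac32e_{13}+\tfrac12e_{12}\big).
\end{gathered}
\end{equation}

\begin{proposition}[Limit profile]\label{prop:profile}
There are $\omega\in(0,0.05)$ and a parameter $\bar z$, with $\gamma=\beta_2=1$, $\alpha_3=a$, $\beta_3>2$, $b_j>0$ and $|h|<1$, at which the following hold.
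\begin{itemize}
\item[(a)] $P>0$ away from the four sites.
\item[(b)] $\phi_{0j}\in(0,\frac12)$, and $\phi_{ij}\in(\frac12,1)$ for $i\ge1$. Moreover $e_{0j}=e_{3j}=0.76$ and, up to errors smaller than $0.002$,
\[
e_{21}=0.805,\qquad e_{13}=0.821,\qquad e_{12}=0.857,\qquad e_{23}=0.894 .
\]
\item[(c)] $F$ is smooth near $\bar z$, $F(\bar z)=0$, and $F'(\bar z)$ is invertible.
\end{itemize}
\end{proposition}

The proof is an explicit computation, which we postpone to Section~\ref{sec:profile}.

Fix a disc $B$ which contains $\{q\le1\}$ in its interior for all $z$ near $\bar z$. Let $\cZ$ be a small closed ball centered at $\bar z$. Its radius will be reduced finitely many times, independently of the parameter $R$ below. In particular, we assume that $\gamma$ and the products $\gamma e_{ij}$ vary by less than $10^{-4}$ on $\cZ$.

\subsection{The material and its Green function}
Let $R$ be large, and set
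\[
\eps=R^{-9/4},\qquad c_1=c_4=R^{-\omega},\qquad c_2=c_3=c_5=c_6=1 .
\]
Constants and $o(1)$ terms refer to $R\to+\infty$ and are uniform in all other data. We write $\asymp$ for comparability up to constants. We write $f\preceq g$ if $f\le C(\log R)^Cg$, and $f\approx g$ if $f\preceq g\preceq f$.

Let $\bar X_i$ be the sites at $\bar z$. The six sides of this quadrangle are parallel to the lines $\{p_j=0\}$. More precisely, for $\{i,j,k\}=\{1,2,3\}$,
\[
p_i(\bar X_j-\bar X_k)=0,\qquad p_{i+3}(\bar X_i-\bar X_0)=0 .
\]
Define $O\in\R^2$ by $p_1(O)=p_4(O-\bar X_0)=R^{-\omega/2}$, and set
\begin{equation}\label{eq:W}
W_R(S)=\sum_{k=0}^3(Sd_k\cdot d_k)^2+\eps^2|S|^2,\qquad d_k=(\bar X_k-O,\,1)\in\R^3 .
\end{equation}
We prove Theorem~\ref{thm:main} for every $W$ with $|W-W_R|\le W_R/R$.

A pressure $\sigma$ on the boundary of the half space produces the displacement $u^\sigma$ which minimizes $\frac12\int W(\sym\nabla u)-\int u_3\,d\sigma$. On the boundary $u^\sigma_3=G*\sigma$, where the Green function $G$ is even and $(-1)$-homogeneous.

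\begin{proposition}[Green function]\label{prop:green}
For $R$ large we have $\hat G(\xi)=2\pi G(\xi^\perp)$, and:
\begin{itemize}
\item[(a)] $\displaystyle G(x)\asymp\frac1{|x|}+\sum_{j=1}^6\frac{c_j}{|p_j(x)|+\eps|x|}$.
\item[(b)] $|\nabla^nG(x)|\le C_n\big(\min_j|p_j(x)|+\eps|x|\big)^{-n}G(x)$ for all $n$.
\item[(c)] There are constants $\kappa_j,\kappa_j'>0$ such that, for $|p_j(x)|=O(|x|/R)$,
\[
G(x)=\frac{(1+o(1))\,\kappa_jc_j}{\sqrt{p_j(x)^2+\kappa_j'\eps^2|x|^2}} .
\]
\end{itemize}
\end{proposition}

This is proved in Section~\ref{sec:green}. Since $c_{j+3}=c_j$, the kernel $G\circ J$ has the same properties, with other constants $\kappa_j,\kappa'_j$. We set
\[
G_k=G\circ J^k,\qquad \|\sigma\|^2=\iint G_k(x-y)\,d\sigma(x)\,d\sigma(y),
\]
where $k$ will be clear from the context. By (a) and the formula for $\hat G$, we have $\|\sigma\|_{\dot H^{-1/2}}\le C\|\sigma\|$. The mass of a nonnegative measure is at most $C\|\sigma\|$ times the square root of the diameter of its support.

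Let $\nu=(\cos\theta,\sin\theta)$, and let $\mathcal R\sigma(\nu,p)$ be the integral of $\sigma$ over the line $\{x\cdot\nu=p\}$. Polar coordinates give
\begin{equation}\label{eq:radon}
G*\sigma(x)=\int_0^\pi G(\nu^\perp)\,\mathcal R\sigma(\nu,x\cdot\nu)\,d\theta .
\end{equation}

The \emph{Hertz pressure} of mass $m$ on the ellipse $E=\{S^{-1}x\cdot x\le1\}$ is the multiple of $\sqrt{(1-S^{-1}x\cdot x)_+}$ with integral $m$. Its Radon transform is
\[
\frac{3m}{4w^3}(w^2-p^2)_+,\qquad w=\sqrt{S\nu\cdot\nu}.
\]

\begin{lemma}[Hertz solution]\label{lem:hertz}
For each positive definite matrix $D$ there is a Hertz pressure $\sigma_D$ on an ellipse $E_D$, depending continuously on $D$, such that $G*\sigma_D=1-Dx\cdot x$ on $E_D$.
\end{lemma}
\begin{proof}
The function $S\mapsto\int_0^\pi G(\nu^\perp)w^{-1}d\theta+\tr(DS)$ is strictly convex and proper on the cone of positive definite matrices. At its minimum,
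\[
\tfrac12\int_0^\pi G(\nu^\perp)\,w^{-3}\,\nu\otimes\nu\,d\theta=D .
\]
By \eqref{eq:radon}, the pressure of mass $2/3$ then has potential $\tr(DS)-Dx\cdot x$ on $E$. A rescaling makes the constant equal to $1$.
\end{proof}

By scaling, the Hertz pressure whose potential is $A\big(r^2-D(x-Z)\cdot(x-Z)\big)$ on its support lives on $Z+rE_D$. Its mass is $Ar^3$ times that of $\sigma_D$.

\subsection{Construction of the candidate}
Set $M=100$ and $\eta=R^{-0.1}$. The \emph{data} of the construction are:
\begin{itemize}
\item parameters $z_k\in\cZ$, for $k\ge0$;
\item nonnegative measures $\tau_k$ on $\overline B$ with $\|\tau_k\|\le R^{-2.28}$, for $k\ge1$;
\item functions $\psi_{k,i}\in W^{M,\infty}(B_{1/\eta})$ with $|\nabla^n\psi_{k,i}|\le\eta^{n+1}$ for $0\le n\le M$, for $k\ge1$ and $i=1,2,3$.
\end{itemize}
In the end, $\tau_k$ will be the pressure of all levels after the $k$-th. The function $\psi_{k,i}$ will be the potential that the $i$-th contact region of level $k$ receives from the other two. With the weak-$*$ topology for the measures, the uniform topology for the functions, and the product topology, the data form a compact convex set $\mathcal K$.

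Level $k$ has its own coordinates, in which the kernel is $G_k$. To $z_k$ we associate the numbers
\[
\lambda=R^{9/4-\gamma},\qquad\rho=\eps\lambda=R^{-\gamma},\qquad m_i=\frac{b_i(\beta_i-\alpha_i)^3}{12\,\kappa_ic_i\log(1/\rho)}\quad(i=1,2,3),
\]
where $\kappa_i$ refers to $G_k$. We define by induction three pressures $\sigma_{k,i}$, located at distance $\asymp\lambda$ from $B$, and a smooth function
\[
V_k=q_k^*+\sum_{i=1}^3G_k*\sigma_{k,i}\qquad\text{on }\overline B .
\]

\emph{Level $0$.} Let $q_0^*=q$. Let $Z_i$ be the orthogonal projection of $\lambda J(\bar X_i-\bar X_0)$ on the midline of the $i$-th strip. Let $\sigma_{0,i}$ be the Hertz pressure of mass $m_i$ on the disc with center $Z_i$ inscribed in that strip.

\emph{Level $k\ge1$.} Write $V=V_{k-1}$, and let $Y_0,\dots,Y_3$ be its local minima given by Proposition~\ref{prop:asymptotics} below. The objects $q,h,\lambda,m_i$ and the strips refer to $z_k$, and $x_*$ is the minimum point of $q$. We zoom in at $Y_0$ by setting
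\[
T(x)=Y_0+\frac{J(x-x_*)}\lambda,\qquad K=\frac{\p_{11}V(Y_0)}{2(1-t^2)(1+h)},\qquad \hat V=\frac{\lambda^2}K\,V\circ T,
\]
and $\hat Y_i=T^{-1}Y_i$. The four wells of $\hat V$ need not fit $z_k$, so we modify them. For the central well we put
\[
q_k^*=q+\Big[\hat V-\hat V(x_*)-\frac1{2K}\sum_{j=1}^2\p_{jj}V(Y_0)\,p_{j+3}(x-x_*)^2\Big].
\]
For $i=1,2,3$, let $Z_i$ be the projection of $\hat Y_i$ on the midline of the $i$-th strip. Let $D_i=\frac12\nabla^2\hat V(\hat Y_i)$, and put
\begin{align*}
f_i(x)&=A_i\big(\hat V(x-Z_i+\hat Y_i)-\hat V(\hat Y_i)-r_i^2\big),\\
N_i&=\{D_i(x-Z_i)\cdot(x-Z_i)\le2r_i^2\}.
\end{align*}
Here $r_i,A_i>0$ are determined by the Hertz pressure whose potential cancels the quadratic Taylor polynomial of $f_i$ at $Z_i$. We require that its ellipse be inscribed in the $i$-th strip and that its mass be $m_i$.

Finally, $\sigma_{k,i}$ is the unique minimizer of
\[
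\tfrac12\|\sigma+\tau_k\|^2+\int\big(f_i+\psi_{k,i}(\cdot-Z_i)\big)\,d\sigma
\]
among nonnegative measures on $N_i$. Thus, for all data, the function
\[
U_{k,i}=f_i+\psi_{k,i}(\cdot-Z_i)+G_k*(\sigma_{k,i}+\tau_k)
\]
satisfies the sign conditions
\begin{equation}\label{eq:EL}
\int U_{k,i}\,d\sigma_{k,i}=0,\qquad\int U_{k,i}\,d\sigma\ge0\quad\text{for all $\sigma\ge0$ on $N_i$ with $\|\sigma\|<\infty$}.
\end{equation}
In particular $U_{k,i}\ge0$ a.e.\ in $N_i$.

\begin{proposition}[Asymptotics]\label{prop:asymptotics}
For $R$ large, all levels are well defined. For every $k\ge0$, the function $V_k$ has a unique minimum point $Y_i=X_i+o(1)$ in a fixed neighborhood of each $\bar X_i$. With $P,X_i,\gamma,\rho,e_{ij}$ evaluated at $z_k$, we have:
\begin{itemize}
\item[(a)] $V_k=P+o(1)$ uniformly in $B$.
\item[(b)] There are numbers $H_{ij}=R^{\gamma e_{ij}+o(1)}$ such that
\[
\Big|\nabla^2V_k(Y_i)-\sum_{j\in I_i}H_{ij}\nabla p_j\otimes\nabla p_j\Big|\le R^{0.73}.
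\]
Moreover $|\nabla^{n+2}V_k|\le R^{0.9}\rho^{-n}$ in $B_\rho(Y_i)$, for $1\le n\le M$.
\item[(c)] There are numbers $\alpha_1',\alpha_2',\alpha_3'$ such that $p_j(Y_i)-\alpha_j'=R^{-\gamma e_{ij}+o(1)}$ for $i\ge1$ and $j\in I_i$.
\item[(d)] Every point of $\{V_k\le0\}$ is joined to some $Y_i$ by a path in this set.
\end{itemize}
In the step that defines level $k\ge1$ we have:
\begin{itemize}
\item[(e)] $q_k^*=q+o(1)$ in $C^{M+2}(\overline B)$, $\diam N_i\approx1$, and $f_i>0$ on $\p N_i$. The mass and the norm of $\sigma_{k,i}$ are at most $R^{0.08}$.
\item[(f)] Write $I_i=\{j,j'\}$ with $H_{ij}\ge H_{ij'}$, these numbers being those of level $k-1$. Then
\[
r_i^2\approx\frac{H_{ij'}}K,\qquad A_i\approx\frac K{c_iH_{ij'}}\Big(1+c_j\sqrt{H_{ij}/H_{ij'}}\Big).
\]
\end{itemize}
\end{proposition}

The proof is in Section~\ref{sec:asymptotics}.

Each level depends continuously on finitely many data. For $Y_i$ this follows from uniqueness. For $\sigma_{k,i}$, in the weak-$*$ topology, it follows from uniqueness and lower semicontinuity of the energy. Here competitors are moved between nearby ellipses by affine maps, and we use that $\tau_k$ is supported away from $N_i$. Since $N_i$ is far from $B$, the function $V_k$ is then continuous in $C^{M+2}(\overline B)$.

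\subsection{The defects}
Consider again the step from level $k-1$ to level $k$. In this subsection $\gamma$ and $e_{ij}$ refer to $z_{k-1}$. The displacement of the $i$-th well is measured by
\[
\cA_i=\lambda^{-1}p_i(\hat Y_i-Z_i)=p_{i+3}(Y_i-Y_0)+O(1/\lambda).
\]
The combination $\mathcal C=\cA_1+\cA_2-\cA_3$ is small for all data. Indeed, the definition of $J$ gives
\[
\sqrt{1-t^2}\;\mathcal C=p_3(Y_1-Y_2)+(1+t)\big(p_2(Y_3-Y_1)+p_1(Y_2-Y_3)\big)+O(1/\lambda).
\]
By Proposition~\ref{prop:asymptotics}(c) and Proposition~\ref{prop:profile}(b),
\[
\mathcal C=R^{-\gamma e_{32}+o(1)}-R^{-\gamma e_{31}+o(1)} .
\]
We therefore replace $\mathcal C$ by
\[
\cD=\frac{\arsinh\big(\mathcal C\,|\nabla^2V(Y_3)|\big)}{\log R}=\gamma(e_{31}-e_{32})+o(1).
\]
The \emph{defect} $F_{k-1}\in\R^{11}$ has the components
\begin{gather*}
V(Y_0)-K\lambda^{-2}q(x_*),\qquad V(Y_i)+K\lambda^{-2}r_i^2\quad(1\le i\le3),\qquad\cA_1,\qquad\cA_3,\\
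\cD,\qquad\log_R\frac{(1-h)\,\p_{11}V(Y_0)}{(1+h)\,\p_{22}V(Y_0)},\qquad\log_RA_3-\cD_+-\tfrac12\cD_-,\\
\log_RA_2,\qquad\log_RA_1,
\end{gather*}
where $\cD_\pm=\max\{\pm\cD,0\}$. It is a continuous function of the data. When it vanishes, the wells have not been modified at all:
\begin{equation}\label{eq:match}
F_{k-1}=0\quad\Longrightarrow\quad q_k^*=\hat V,\qquad Z_i=\hat Y_i,\qquad f_i=\hat V .
\end{equation}

We claim that
\begin{equation}\label{eq:limit}
F_{k-1}=F(z_{k-1})+o(1).
\end{equation}
For the first eight components this follows from the above and from Proposition~\ref{prop:asymptotics}(a), (b), (f). For the last three we use (f), with $K=R^{\gamma e_{01}+o(1)}$.
\begin{itemize}
\item For $i=1$ we have $(j,j')=(2,3)$ and $c_i=R^{-\omega}$. For $i=2$ we have $(j,j')=(3,1)$ and $c_i=1$. In both cases $c_j=1$, and we get the last line of \eqref{eq:F}.
\item For $i=3$ and $j=1$, the bracket in (f) is $\asymp1$, because $c_1=R^{-\omega}$ and $\cZ$ is small. For $i=3$ and $j=2$, it is $R^{\cD_-/2+o(1)}$. In both cases $\log_RA_3=\gamma(e_{01}-e_{31})+\cD_++\frac12\cD_-+o(1)$.
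\end{itemize}

\subsection{Existence of solutions}
We define a continuous map on $\mathcal K$ by
\begin{align*}
z_k'&=z_k-F'(\bar z)^{-1}F_k,\\
\tau_{k-1}'&=K\lambda^{-3}\,T_\#\Big(\tau_k+\sum_i\sigma_{k,i}\Big),\\
\psi_{k,i}'(x)&=\sum_{j\ne i}G_k*\sigma_{k,j}\,(x+\hat Y_i-\hat Y_j+Z_j),
\end{align*}
where $K,\lambda,T,\hat Y_i,Z_i$ are those of the step defining level $k$. Notice that
\begin{equation}\label{eq:Klambda}
R^{0.759}\le K\le R^{0.761},\qquad R^{1.249}\le\lambda\le R^{1.251}.
\end{equation}
For $R$ large this map preserves $\mathcal K$:
\begin{itemize}
\item As $\cZ$ is small, $z\mapsto z-F'(\bar z)^{-1}F(z)$ sends it into the concentric ball of half the radius. So $z_k'\in\cZ$ by \eqref{eq:limit}.
\item The measure $\tau'_{k-1}$ is supported near the four sites. By scaling, its norm is at most $4K\lambda^{-5/2}R^{0.08}\le R^{-2.28}$.
\item For distinct $i,j\ge1$, Proposition~\ref{prop:asymptotics}(c) gives $|p_n(Y_i-Y_j)|\ge R^{-0.83}$ for the common edge $n$. The other five forms are $\asymp1$ in absolute value on $Y_i-Y_j$. So all six forms exceed $R^{0.41}$ in absolute value on $\hat Y_i-\hat Y_j$. By Proposition~\ref{prop:green}, $|\nabla^n\psi'_{k,i}|\le R^{0.08-0.4(n+1)}\le\eta^{n+1}$.
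\end{itemize}
By the Schauder--Tychonoff theorem there is a fixed point. At the fixed point all the defects vanish.

Set $\tau_0=\tau_0'$ and $U_k=V_k+G_k*\tau_k$ on $B$. By \eqref{eq:match} and the fixed point equations,
\begin{equation}\label{eq:rescale}
\frac{\lambda^2}K\,U_{k-1}\circ T=\begin{cases}U_k&\text{in }B,\\U_{k,i}&\text{in }N_i.\end{cases}
\end{equation}
By Proposition~\ref{prop:asymptotics}(e), $\hat V>0$ on $\p B$ and on each $\p N_i$. Hence (d) gives
\[
U_{k-1}\ge V_{k-1}>0\qquad\text{in}\quad B\setminus T(B\cup N_1\cup N_2\cup N_3).
\]
With \eqref{eq:EL}, this shows that $U_{k-1}\ge0$ a.e.\ outside $T(B)$.

Write $T_k,K_k,\lambda_k$ for the objects of the $k$-th step. The sets $T_1\cdots T_k(B)$ shrink to a point $x_\infty$. The measure $\tau_0$ is the sum of the rescaled $\sigma_{k,i}$ with $k\ge1$, because the remainders tend to zero in norm. Therefore
\begin{equation}\label{eq:complementarity}
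U_0\ge0\quad\text{a.e.\ in }B,\qquad\int U_0\,d\tau_0=0 .
\end{equation}

The plane $\{x_3=0\}$ is noncharacteristic. So the equilibrium equations have a quadratic polynomial solution $u^q$ with zero traction and boundary value $(0,0,q_0^*)$. Put
\[
u=u^q+u^\sigma,\qquad\sigma=\tau_0+\sum_i\sigma_{0,i}.
\]
By Korn's inequality $u$ is locally $H^1$. On $B$ its normal displacement is $U_0$ and its traction is the pressure $\tau_0$.

Let $v$ be a competitor in the half ball over $B$. The first variation of the energy in the direction $v-u$ is
\[
2\langle\tau_0,v_3-u_3\rangle=2\langle\tau_0,v_3\rangle\ge0,
\]
by \eqref{eq:complementarity}. By convexity, $u$ solves the Signorini problem.

It remains to find the frequency. We have $\int_BU_k=\int_BP+o(1)\asymp1$. By \eqref{eq:rescale}, the average of $U_0$ over $T_1\cdots T_k(B)$ is comparable to $\prod_{j\le k}K_j\lambda_j^{-2}$. Since $J^2=\mathrm{Id}$, this set lies between two discs centered at $x_\infty$ with radii comparable to $\prod_{j\le k}\lambda_j^{-1}$. By \eqref{eq:Klambda},
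\[
\lambda_j^{-1.394}\le K_j\lambda_j^{-2}\le\lambda_j^{-1.39}.
\]
Now fix $R$. The ratios of consecutive radii are bounded and $U_0\ge0$, so \eqref{eq:order} follows after a translation and a dilation. \qed

\section{Asymptotics for $R\to+\infty$}\label{sec:asymptotics}
We prove Proposition~\ref{prop:asymptotics} by induction on $k$, and we drop the index $k$. From level $k-1$ we use only that each $Y_i$ is close to $\bar X_i$, the two inequalities in (b), and
\begin{equation}\label{eq:H}
H_{ij}\ge R^{0.759},\qquad H_{ij}/H_{ij'}\le R^{0.094}.
\end{equation}
Hence constants and errors do not accumulate from one level to the next.

We first determine the size of the Hertz solutions. Then we approximate $\sigma_i$ to high order, which is needed to resolve the edges of its ridge. Finally we locate the minima of $V$.

\subsection{The Hertz solutions}
Let $k\ge1$. By Proposition~\ref{prop:green}(a), $G$ is comparable to a sum of seven terms of the form $c/|Lx|$, with $L$ linear. In any linear coordinates with condition number at most $R$, each $L$ has condition number at most $R^4$. Hence in such coordinates
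\begin{equation}\label{eq:log}
\int_0^\pi G(\nu)\,d\theta\le C\log R\,\min_\nu G(\nu),\qquad\min_\nu G(\nu)\approx\sum c/\|L\| .
\end{equation}

Choose coordinates in which $N_i=\overline B_{\sqrt2}$, so that the Hertz potential is $A_ir_i^2(1-|x|^2)$. Let $w_1\ge w_2$ be the semiaxes of the Hertz ellipse, and take them along the coordinate axes. By \eqref{eq:radon}, $w_1^2+w_2^2=1$ and
\[
\frac{c\min G}{w_1w_2^2}\le\int_0^\pi G(\nu^\perp)\frac{\nu_2^2}{w^3}\,d\theta=\int_0^\pi G(\nu^\perp)\frac{\nu_1^2}{w^3}\,d\theta\le\frac{\int G}{w_1^2w_2}.
\]
So $w_1\approx w_2\approx1$. Evaluating the potential at the center, we get
\begin{equation}\label{eq:depth}
A_ir_i^2\approx m_i\min_\nu G(\nu)\qquad\text{in these coordinates}.
\end{equation}

Return to the coordinates of level $k$. By (b),
\[
D_ix\cdot x\asymp K^{-1}\big(H_{ij}\,p_{j+3}(x)^2+H_{ij'}\,p_{j'+3}(x)^2\big).
\]
Thus the oscillation of $p_n$ on $N_i$ is $\asymp\diam N_i$ for $n\ne j+3$. For $n=j+3$ it is smaller by the factor $\sqrt{H_{ij'}/H_{ij}}$.

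The Hertz ellipse is inscribed in the $i$-th strip, and $i\ne j+3$. Hence $\diam N_i\approx1$ and $r_i^2\approx H_{ij'}/K$. Now \eqref{eq:log} and \eqref{eq:depth} give
\[
A_ir_i^2\approx c_i^{-1}\Big(1+c_j\sqrt{H_{ij}/H_{ij'}}\Big).
\]
This proves (f). It also shows that $A_ir_i^2\succeq1$, and that the squared norm of the Hertz pressure is at most $m_iA_ir_i^2\le R^{0.15}$.

The product of $\lambda$ with the $\rho$ of level $k-1$ is at least $R^{0.248}$. By (b), within distance $R^{0.24}$ of $x_*$ and of each $\hat Y_i$,
\begin{equation}\label{eq:taylor}
|\nabla^{n+2}\hat V|\le CK^{-1}R^{0.9-0.248n}\le K^{-1}R^{0.759}\eta^n,\qquad1\le n\le M .
\end{equation}
Also $|\p_{12}V(Y_0)|\le R^{0.73}=o(K)$. It follows that $q^*=q+o(1)$ in $C^{M+2}(\overline B)$, and that $f_i=(1+o(1))A_ir_i^2>0$ on $\p N_i$.

\subsection{High order approximation of the pressure}
Let $Q_0=1-|y|^2$, and let $\varrho$ be a fixed large power of $\log R$. Let $Q$ be a real polynomial of bounded degree whose coefficients are within $\varrho^{-C}$ of those of $Q_0$, with $C$ large. Put
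\[
\sigma_Q=\sqrt{Q_+}\ \mathbf 1_{B_2}.
\]

Fix $\nu$ and $|p|\le\varrho$. By Rouch\'e's theorem, in the complex disc $|s|\le3\varrho$ we can write
\[
Q(p\nu+s\nu^\perp)=(s-s_1)(s_2-s)\,\Theta(s),
\]
with $\Theta$ close to $1$. The zeros $s_1,s_2$ are real or conjugate. Define
\begin{align*}
\Lambda_Q(\nu,p)&=\frac i2\oint_{|s|=3\varrho}\sqrt{-Q(p\nu+s\nu^\perp)}\,ds\\
&=(s_2-s_1)^2\int_0^1\sqrt{\varsigma(1-\varsigma)\,\Theta(s_1+\varsigma(s_2-s_1))}\,d\varsigma,
\end{align*}
where the first root is the branch close to $s$.

The first formula shows that $\Lambda_Q$ is smooth in $(\nu,p)$ and holomorphic in the coefficients of $Q$, with all derivatives $\preceq1$. Also $\Lambda_{Q_0}=\frac\pi2(1-p^2)$. The second formula shows that $\Lambda_Q$ has the sign of $(s_2-s_1)^2$, and that $\mathcal R\sigma_Q=(\Lambda_Q)_+$. So, if we set
\[
\cV(Q)(y)=\int_0^\pi G(\nu^\perp)\,\Lambda_Q(\nu,y\cdot\nu)\,d\theta,
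\]
then \eqref{eq:radon} gives
\begin{equation}\label{eq:sign}
G*\sigma_Q-\cV(Q)=\int_0^\pi G(\nu^\perp)\,(\Lambda_Q)_-(\nu,y\cdot\nu)\,d\theta\ge0\qquad\text{in }B_\varrho .
\end{equation}
Equality holds on the support of $\sigma_Q$. In other words, each $\sigma_Q$ is the exact contact pressure for the well $-\cV(Q)$.

\begin{lemma}\label{lem:approx}
Let $y$ be affine coordinates in which the Hertz pressure of the $i$-th well is $C_i\sigma_{Q_0}$. There is a polynomial $Q$ of bounded degree, with $|Q-Q_0|\preceq\eta$ coefficientwise, such that $\sigma_i^0=C_i\sigma_Q$ satisfies
\[
\|\sigma_i-\sigma_i^0\|\le2R^{-2.28}.
\]
\end{lemma}
\begin{proof}
For $k=0$ take $Q=Q_0$. Let $k\ge1$, and choose $\varrho$ so that $N_i\subset B_\varrho$ in the $y$ coordinates. Divide all potentials by $A_ir_i^2$ and absorb $C_i$ in the kernel. By \eqref{eq:log}, the new kernel has $\int G\approx\min G\approx1$.

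By \eqref{eq:H}, \eqref{eq:taylor} and the bounds on $\psi_i$, Taylor's formula gives in $N_i$
\[
\frac{f_i+\psi_i(\cdot-Z_i)}{A_ir_i^2}=-\cV(Q_0)+\sum_{n=1}^{M-1}\eta^n\Psi_n+\text{remainder}.
\]
Here the $\Psi_n$ are polynomials of degree at most $n+2$ with coefficients $\preceq1$, and the remainder is $\preceq\eta^M$ in absolute value.

The derivatives of $\Lambda_Q$ with respect to $Q$ at $Q_0$ are contour integrals of a polynomial times $(s^2+p^2-1)^{\frac12-n}$. Expanding at $s=\infty$, we see that they are polynomials in $p$. Hence all derivatives of $\cV$ at $Q_0$ send polynomials to polynomials, and $\cV'(Q_0)$ does not raise the degree.

In $B_1$ we have $\cV'(Q_0)\dot Q=G*\dot\sigma$, with $\dot\sigma=\frac12\dot Q\,Q_0^{-1/2}\,\mathbf 1_{B_1}$. By Plancherel's formula,
\[
\int\dot\sigma\ \cV'(Q_0)\dot Q\ge c\min G\ \|\dot\sigma\|^2_{\dot H^{-1/2}} .
\]
So $\cV'(Q_0)$ is invertible on the polynomials of any fixed degree, with inverse of norm $\preceq1$.

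We can therefore choose $Q=Q_0+\sum_{n=1}^{M-1}\eta^nQ_n$, solving for one $Q_n$ at a time, so that
\[
\Big|\cV(Q)-\cV(Q_0)+\sum_n\eta^n\Psi_n\Big|\preceq\eta^M\qquad\text{in }B_\varrho .
\]
The $Q_n$ have bounded degrees and coefficients $\preceq1$.

Undo the normalization. By \eqref{eq:sign}, the function $G*\sigma_i^0+f_i+\psi_i(\cdot-Z_i)$ is within $R^{-9}$ of a function which is nonnegative in $N_i$ and vanishes on the support of $\sigma_i^0$. This support lies in $N_i$. Testing against $\sigma_i-\sigma_i^0$ and using \eqref{eq:EL}, we find
\[
\|\sigma_i-\sigma_i^0\|^2\le\|\tau\|\,\|\sigma_i-\sigma_i^0\|+R^{-9}\int d(\sigma_i+\sigma_i^0).
\]
The last integral is $\preceq\|\sigma_i-\sigma_i^0\|+\|\sigma_i^0\|$, and $\|\sigma_i^0\|\le CR^{0.075}$. The lemma follows.
\end{proof}

The lemma gives the bounds on the mass and the norm of $\sigma_i$. This completes the proof of (e).

\subsection{The ridges}
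Set
\[
\Phi(s)=\frac12+\frac{\sgn(s)\log(1+|s|/\rho)}{2\log(1/\rho)} .
\]
This function is increasing, and
\begin{equation}\label{eq:Phi}
|s|+\rho=\rho^{\,1-|2\Phi(s)-1|}.
\end{equation}

\begin{lemma}\label{lem:ridge}
Let $v=G*\sigma_j$, with $j\in\{1,2,3\}$. There are $\alpha_j'=\alpha_j+o(1)$ and $\beta_j'=\beta_j+o(1)$ such that, with $s_j=\min\{p_j-\alpha_j',\beta_j'-p_j\}$, we have in $B$
\begin{gather*}
v=b_j(\pi_j)_++o(1),\qquad\nabla v=b_j\Phi(s_j)\nabla\pi_j+o(1),\\
\nabla^2v=H_j\,\nabla p_j\otimes\nabla p_j+O(R^{0.725}),\qquad H_j\asymp\frac1{(|s_j|+\rho)\log R},\\
|\nabla^{n+2}v|\le C\,(H_j+R^{0.725})\,\rho^{-n}\qquad\text{for }1\le n\le M .
\end{gather*}
\end{lemma}
\begin{proof}
We drop the index $j$. First we replace $\sigma$ by $\sigma^0$. Let $\chi$ be a standard cutoff, equal to $1$ on $N$ and supported in its unit neighborhood. For $x\in B$ and $y$ in the support of $\chi$, Proposition~\ref{prop:green} gives
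\[
|\nabla^nG(x-y)|\le C\big(|p(x-y)|+\rho\big)^{-1-n}.
\]
Interpolating between $L^2$ and $\dot H^1$, we get $\|\chi\nabla^nG(x-\cdot)\|_{\dot H^{1/2}}\preceq\rho^{-1-n}$. By Lemma~\ref{lem:approx},
\[
|\nabla^nG*(\sigma-\sigma^0)|\preceq R^{-2.28}\rho^{-1-n}\qquad\text{in }B .
\]
This is $o(1)$ for $n\le1$, and at most $R^{0.725}\rho^{2-n}$ for $n\ge2$. So it suffices to treat $v^0=G*\sigma^0$.

Let $\mathbf e$ be the unit vector with $p(\mathbf e)=0$ and $d:=Z\cdot\mathbf e>0$, so that $d\asymp\lambda$. Let $\mathbf n\perp\mathbf e$ satisfy $p(\mathbf n)=1$. The lines from $B$ to the support of $\sigma^0$ have directions $\mathbf e+(\zeta/d)\mathbf n$, with $\zeta$ in a bounded interval. The integral of $\sigma^0$ over such a line through $x$ is
\[
\frac{6m}{|\mathbf n|(\beta-\alpha)^3}\,\Pi(x,\zeta)_+,
\]
where $\Pi$ is the smooth function obtained from $\Lambda_Q$ by the affine change of coordinates.

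The Hertz ellipse has diameter $\preceq1$, and its width across these lines is $\asymp1$. The direction of the lines varies at rate $O(1/\lambda)$. Hence
\[
\Pi(x,\zeta)=\Pi_0(p(x)+\zeta)+O(R^{-1.2}),\qquad\Pi_0(p)=(p-\alpha)(\beta-p)+o(1),
\]
and both estimates hold with any fixed number of derivatives. Let $\alpha',\beta'$ be the zeros of $\Pi_0$. The zeros of $\Pi(x,\cdot)$ are then
\[
\zeta_-(x)=\alpha'-p(x)+O(R^{-1.2}),\qquad\zeta_+(x)=\beta'-p(x)+O(R^{-1.2}),
\]
and $R^{-1.2}=o(\rho)$.

By \eqref{eq:radon}, Proposition~\ref{prop:green}(c) and the choice of $m$,
\[
v^0(x)=b\int_{\zeta_-(x)}^{\zeta_+(x)}\Gamma(\zeta)\,\Pi(x,\zeta)\,d\zeta,\qquad\Gamma(\zeta)=\frac{1+o(1)}{2\log(1/\rho)\sqrt{\zeta^2+\kappa'\eps^2d^2}} .
\]
Here $\eps d\asymp\rho$, and $|\Gamma^{(n)}|\le C\rho^{-n}\Gamma$ by Proposition~\ref{prop:green}(b).

The kernel $\Gamma$ is an approximate identity, and $\int_{\zeta_-}^{\zeta_+}\Gamma=\Phi(s)+o(1)$. This gives the formulas for $v^0$ and $\nabla v^0$. Next,
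\[
\nabla^2v^0=b\int_{\zeta_-}^{\zeta_+}\Gamma\,\nabla_x^2\Pi\,d\zeta+b\sum_\pm\Gamma(\zeta_\pm)\,|\p_\zeta\Pi(x,\zeta_\pm)|\,\nabla\zeta_\pm\otimes\nabla\zeta_\pm .
\]
The integral is $O(1)$, and the sum is $H\,\nabla p\otimes\nabla p+o(1)$ with $H$ as stated. Each further derivative costs at most a factor $C/\rho$.
\end{proof}

\subsection{The minima}
Item (a) follows from Lemma~\ref{lem:ridge}, since $q^*=q+o(1)$.

Near $X_i$ we use $(s_j)_{j\in I_i}$ as affine coordinates. Lemma~\ref{lem:ridge} and \eqref{eq:phi} give
\begin{equation}\label{eq:gradient}
\p_{s_j}V=b_j(\beta_j-\alpha_j)\big(\Phi(s_j)-\phi_{ij}\big)+O(|x-X_i|)+o(1).
\end{equation}
Consider the parallelograms
\[
\Omega_i=\{|s_j|\le s_0,\ j\in I_i\},\qquad\Omega_i'=\{|\Phi(s_j)-\phi_{ij}|\le10^{-3},\ j\in I_i\}.
\]
We fix $s_0$ small, independently of $R$ and of the radius of $\cZ$. Then in $\Omega_i$ the derivative $\p_{s_j}V$ has the sign of $\Phi(s_j)-\phi_{ij}$ whenever $|\Phi(s_j)-\phi_{ij}|\ge10^{-3}$. So any point of $\Omega_i$ can be moved to $\Omega_i'$, one coordinate at a time, while $V$ strictly decreases.

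In $\Omega_i'$ we have $H_j\ge R^{0.75}$ for both $j\in I_i$, by \eqref{eq:Phi}. Hence $V$ is strictly convex there. It follows that $V$ has a unique minimum point $Y_i$ in $\Omega_i$, which is interior to $\Omega_i'$. Every point of $\Omega_i$ is joined to $Y_i$ by a path along which $V$ decreases.

If $\cZ$ is small, then $V>0$ outside the sets $\Omega_i$, by (a) and Proposition~\ref{prop:profile}(a). This proves (d).

Finally, $\Omega_i'$ lies within $o(1)$ of $X_i$, so \eqref{eq:gradient} gives $\Phi(s_j(Y_i))=\phi_{ij}+o(1)$. By \eqref{eq:Phi},
\[
|s_j(Y_i)|=R^{-\gamma e_{ij}+o(1)},
\]
and $s_j(Y_i)>0$ for $i\ge1$ because $\phi_{ij}>\frac12$. This proves (c).

Item (b) follows from Lemma~\ref{lem:ridge}, with $H_{ij}=H_j(Y_i)$. Indeed, $H_j$ changes by a bounded factor in $B_\rho(Y_i)$, and it is bounded there for $j\notin I_i$. The bounds \eqref{eq:H} at level $k$ follow from Proposition~\ref{prop:profile}(b). The induction is complete. \qed

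\section{The limit profile}\label{sec:profile}
We prove Proposition~\ref{prop:profile}. We exhibit a one-parameter family on which the first nine components of $F$ vanish and the tenth changes sign.

Take $\gamma=\beta_2=1$, $\alpha_3=a$ and $\ell_0=0$. With $\bar\phi=1-\frac a2$, set
\[
b_{1,2}=2(1+t^2)\pm2h(1-t^2),\qquad\ell_j=-\bar\phi\,b_j\quad(j=1,2).
\]
Then $b_1+b_2=4.2304$ and
\[
q=\tfrac12b_1x_1^2-4tx_1x_2+\tfrac12b_2x_2^2-\bar\phi\,(b_1x_1+b_2x_2).
\]
Write $y=p_3-a$, and choose $b_3,\beta_3$ so that $b_3\pi_3=y(g-b_3y)$, with
\[
b_3=\frac{2ta^2}{(1+t)^2}=0.18031\ldots,\qquad g=4t+2b_3(1+t)=1.40717\ldots
\]
At $X_0$ we have $y=1+t$. There $b_3\pi_3$ has slope $4t$ in $y$, and value $6t+2t^3=-q(X_0)$. On the segment $[0,1]\times\{0\}$,
\begin{equation}\label{eq:side}
P=\tfrac12b_1x_1(a-x_1)+b_3(\pi_3)_+,
\end{equation}
and symmetrically on $\{0\}\times[0,1]$. So $P$ vanishes at the four sites.

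Solving \eqref{eq:phi}, we find $\phi_{3j}=\bar\phi$, $\phi_{0j}=1-\bar\phi$ and
\[
\phi_{13}=\frac{ab_1}{2g},\qquad\phi_{12}=1-\frac{2a^3}{b_2},\qquad\phi_{23}=\frac{ab_2}{2g},\qquad\phi_{21}=1-\frac{2a^3}{b_1}.
\]
We use $b_1\in[2.18,\,2.185]$ as the parameter. In this range the last four numbers lie in $(\frac12,1)$. Thus $e_{0j}=e_{3j}=a$, and
\begin{align*}
e_{21}&=4a^3/b_1\in(0.8036,\,0.8055),&e_{13}&=2-ab_1/g\in(0.8198,\,0.8227),\\
e_{12}&=4a^3/b_2\in(0.8563,\,0.8585),&e_{23}&=2-ab_2/g\in(0.8925,\,0.8954).
\end{align*}
This gives (b), and the first nine components of $F$ vanish. The tenth is
\begin{equation}\label{eq:tenth}
1+a-\frac{6a^3}{b_1}-\frac{ab_2}{2g}.
\end{equation}
It has positive derivative along the family. It equals $-0.0018\ldots$ at $b_1=2.18$ and $0.0022\ldots$ at $b_1=2.185$. Let $\bar z$ be its zero, and set
\[
\omega=\tfrac32e_{13}-\tfrac12e_{12}-a\in(0.04,\,0.05).
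\]
Then $F(\bar z)=0$.

\medskip
\emph{Proof of} (a). The line $\{y=0\}$ cuts the unit square into a triangle and a pentagon. In each piece, $P$ is strictly concave in the directions $(1,0)$, $(0,1)$ and $(1,-1)$. So its minimum over the square is attained only at vertices of the pieces. The vertices other than the sites are $(1,0)$ and $(0,1)$. By \eqref{eq:side}, the values there are $t(g-b_3t-\frac12b_j)>0$, with $j=1,2$.

Outside the square we use only $2<b_1,b_2<2.2$, so the two variables play symmetric roles. There are four cases.
\begin{itemize}
\item If $x_1,x_2\le0$, then $P=q>0$ away from the origin.
\item If $x_1,x_2\ge1$, then $P\ge q+b_3\pi_3$. This polynomial vanishes at $X_0$, with gradient $\frac a2(b_1,b_2)$. It is convex, because $b_j-2b_3>4t+2b_3$. So $P>0$ away from $X_0$.
\item If $x_1>1$ and $0\le x_2\le1$, then $\p_1P\ge b_1(x_1-\bar\phi)-2b_3(x_1-1)>0$. So $P(x)>P(1,x_2)\ge0$.
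\item If $x_1\ge0$ and $x_2<0$, then $\p_2P\le-4tx_1-\bar\phi b_2+g\,\mathbf 1_{\{x_1>a\}}<0$. So $P(x)>P(x_1,0)\ge0$.
\end{itemize}

\medskip
\emph{Proof of} (c). No $\phi_{ij}$ equals $\frac12$, and no site lies on a third edge. So $F$ is smooth near $\bar z$.

Let $F'(\bar z)\dot z=0$. The components $P(X_3)$, $p_4(X_1-X_0)$ and $p_6(X_3-X_0)$ give $\dot\ell_0=\dot\beta_2=\dot\alpha_3=0$. The second line of \eqref{eq:F} gives
\[
\dot\phi_{31}=\dot\phi_{32}=-\dot\phi_{01}=-\dot\phi_{02}=:\dot\phi .
\]
Let $q_j$ be the coefficient of $x_j^2$ in $q$, and let $g_0$ be the slope in $y$ of $b_3\pi_3$ at $X_0$. Whenever $\ell_0=0$, $\beta_2=1$ and $\alpha_3=a$, we have for $j=1,2$
\[
(\phi_{0j}+\phi_{3j})\,b_j=2q_j-4t+g_0,\qquad P(X_j)=a\big(aq_j-(\phi_{3j}-t)b_j\big).
\]
Differentiating, and using $\bar\phi-t=\frac a2$, we get
\[
\dot b_j=2\dot q_j+\dot g_0,\qquad b_j\dot\phi+\tfrac a2\dot g_0=0 .
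\]
Since $b_1\ne b_2$, it follows that $\dot\phi=\dot g_0=0$.

The sum $q_1+q_2$ is constant, so $q(X_0)$ is stationary. By the component $P(X_0)$, the value of $b_3\pi_3$ at $X_0$ is stationary as well. Together with $\dot g_0=0$, this gives $\dot b_3=\dot\beta_3=0$.

Thus, apart from its last entry, $\dot z$ is tangent to our family. Since \eqref{eq:tenth} has nonzero derivative, $\dot h=0$. The last component of $F'(\bar z)\dot z$ is now $-\omega\dot\gamma$, so $\dot z=0$. \qed

\section{The Green function}\label{sec:green}
We prove Proposition~\ref{prop:green}. For $\xi\in\R^2\setminus\{0\}$ and $U\in H^1((0,\infty);\mathbb C^3)$, set
\[
\cE(U)=\int_0^\infty W\Big(\sym\big(U\otimes(i\xi,0)+U'\otimes(0,0,1)\big)\Big)\,ds,
\]
where $W$ is extended as a Hermitian form. Taking the Fourier transform along the boundary gives
\[
\hat G(\xi)=\sup_U\frac{|U_3(0)|^2}{\cE(U)} .
\]
This function is even and $(-1)$-homogeneous. Fourier inversion in polar coordinates then gives $G(x)=\hat G(x^\perp)/2\pi$.

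So we may assume $|\xi|=1$. For (a) and (c) we may also assume $W=W_R$, since this changes $\hat G$ by a factor $1+O(1/R)$. The test function $(0,0,e^{-s})$ gives $\hat G\ge c$.

Put $f_k=d_k\cdot U$ and $\mu_k=\xi\cdot(\bar X_k-O)$. The $k$-th fiber contributes $\|f_k'+i\mu_kf_k\|_{L^2}^2$ to $\cE$. Any three of the $d_k$ are independent. So the four $f_k$ satisfy one linear relation, whose coefficients are all $\asymp1$ in absolute value.

\medskip
\textbf{Claim.} If $\mu_k$ is at distance at least $c$ from the other three, then $\|f_k\|_{H^1}^2\le C\cE(U)$.

\emph{Proof of the Claim.} On a unit interval $I$, each $f_l$ is within $C\|f_l'+i\mu_lf_l\|_{L^2(I)}$ of a multiple of $e^{-i\mu_ls}$ in $H^1(I)$. The function $e^{-i\mu_ks}$ stays at a positive distance from the span of the other three exponentials, even if some of those coalesce. Hence the linear relation gives
\[
\|f_k\|_{H^1(I)}\le C\sum_l\|f_l'+i\mu_lf_l\|_{L^2(I)} .
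\]
Squaring and summing over the intervals proves the Claim.

\medskip
If $\xi^\perp$ stays away from the directions of the six sides, the Claim applies to every $k$. Then $\|U\|^2_{H^1}\le C\cE(U)$ and $\hat G\le C$.

Suppose now that $\xi^\perp$ is close to the direction of one side. After relabeling, let it be $\bar X_0\bar X_1$. Put
\[
\delta=\mu_0-\mu_1,\qquad r=|\delta|+\eps,\qquad\mathbf n=d_2\times d_3 .
\]
The six directions are distinct, so the Claim applies to $f_2$ and $f_3$. With $\varphi=f_1/(d_1\cdot\mathbf n)$, we obtain
\begin{equation}\label{eq:mode}
\|U-\varphi\,\mathbf n\|_{H^1}^2\le C\cE(U).
\end{equation}
Thus $\varphi'+i\mu_0\varphi$ and $\varphi'+i\mu_1\varphi$ are both bounded by $C\sqrt{\cE}$ in $L^2$, and so is $\delta\varphi$. Korn's inequality in the half space gives $\eps\|U\|_{L^2}\le C\sqrt\cE$. Altogether,
\begin{equation}\label{eq:coercive}
r^2\|U\|_{L^2}^2\le C\cE(U).
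\end{equation}

Let $a_k=d_k\cdot\mathbf n$ for $k=0,1$, and let $a_*=|\sym(\mathbf n\otimes(\xi,-\mu_1))|$. These numbers have nonzero limits as $r\to0$. We show that
\begin{equation}\label{eq:peak}
\sup_U\frac{|\varphi(0)|^2}{\cE(U)}=\frac{1+o(1)}{\sqrt{a_0^2a_1^2\delta^2+(a_0^2+a_1^2)a_*^2\eps^2}}\qquad\text{as }r\to0 .
\end{equation}

It is enough to consider sequences with $(\delta/r,\eps/r)\to(\bar\delta,\bar\eps)$. Write $U(s)=e^{-i\mu_1s}\tilde U(rs)$, and normalize $\cE(U)=r$. By \eqref{eq:mode} and \eqref{eq:coercive}, $\tilde U$ is bounded in $H^1$, and its weak limits have the form $\tilde\varphi\,\mathbf n$. Dropping the fibers $2$ and $3$, lower semicontinuity gives
\[
\liminf\frac{\cE(U)}r\ge\int_0^\infty a_0^2|\tilde\varphi'+i\bar\delta\tilde\varphi|^2+a_1^2|\tilde\varphi'|^2+a_*^2\bar\eps^2|\tilde\varphi|^2 .
\]
Conversely, if $\tilde U=\tilde\varphi\,\mathbf n$ with $\tilde\varphi$ fixed, then $\cE(U)/r$ converges to the right-hand side. The minimum of the right-hand side under $\tilde\varphi(0)=1$ is attained by an exponential, and equals
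\[
\sqrt{a_0^2a_1^2\bar\delta^2+(a_0^2+a_1^2)a_*^2\bar\eps^2}.
\]
This proves \eqref{eq:peak}.

By \eqref{eq:mode}, $U_3(0)=\mathbf n_3\varphi(0)+O(\sqrt\cE)$. Hence $\sqrt{\hat G}$ equals $|\mathbf n_3|$ times the square root of \eqref{eq:peak}, up to a bounded error. Now
\[
|\mathbf n_3|=|\det(\bar X_2-O,\ \bar X_3-O)|
\]
is a constant times the distance from $O$ to the line of the opposite side.

Return to the original labels. The point $O$ tends to $(0,-a/t)$, which lies on the lines $\bar X_2\bar X_3$ and $\bar X_0\bar X_1$, and on none of the other four. These two sides are opposite to each other, and they correspond to $p_1$ and $p_4$. The distances from $O$ to them are constant multiples of $R^{-\omega/2}$.

So, for the side parallel to $\{p_j=0\}$, the ratio $\mathbf n_3^2/c_j$ has a positive limit. This proves (a). It also proves (c), because $c_j/r\to+\infty$ when $r=O(1/R)$.

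For (b), let $W$ be general again, and put $r=\min_j|p_j(\xi^\perp)|+\eps$. Then \eqref{eq:coercive} holds for every unit $\xi$. The sesquilinear form associated with $\cE$ is a polynomial in $\xi$. By \eqref{eq:coercive}, a complex perturbation of $\xi$ of size $cr$ changes this form by at most $\frac12$ in the operator norm defined by $\cE$. By a Neumann series, $\hat G$ extends holomorphically to the complex ball of radius $cr$ about $\xi$, where it is bounded by $2\hat G(\xi)$. Cauchy's estimates give (b). \qed

\end{document}
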